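# Minimal surfaces determine the ambient metric from one boundary arc and one detector

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Σ be a compact, orientable, nondegenerate minimal surface in a Riemannian three-manifold, and move its boundary along an arbitrarily short arc. We prove that the resulting areas determine Σ and the ambient metric in a neighbourhood of its interior. So does the height or the slope of the perturbed surfaces at a single unknown point. Using the recently announced solution of the anisotropic Calderón problem, we also obtain results in all higher dimensions.

## 1. Introduction

### 1.1 Previous results

Cârstea, Lassas, Liimatainen and Oksanen [CLLO] proved that the Dirichlet-to-Neumann (DN) map of the minimal surface equation in a product $\Sigma\times\mathbb R$, given on all of $\partial\Sigma$, determines the surface $(\Sigma,g)$. The strongest related results known to me are these.

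- Alexakis, Balehowsky and Nachman [ABN] recover certain foliated three-balls from least areas.
- Cârstea, Lassas, Liimatainen and Tzou [CLLT1] and Cârstea, Liimatainen and Tzou [CLT] recover an oriented nondegenerate minimal surface in a general three-manifold, with its two fundamental forms. They use the whole boundary.
- The paper [CLLT2] recovers the ambient metric on three-dimensional regions foliated by minimal surfaces. It uses the whole boundary of every leaf and a known exterior region. The leaves are necessarily stable.
- The papers [BLST] and [ALLS] treat analytic metrics and area-simple three-balls, respectively. They use finite-dimensional families of surfaces and are complementary to this work.
- The preprint [O] solves the smooth anisotropic Calderón problem in dimension $n\ge3$, with inputs and observations on the same boundary patch. By linearization, this extends [CLLO] to products with $n\geq 3$ and such data.
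- Salo and Tzou [ST] recover a coefficient of a semilinear equation from measurements at one point, when the geometry is known.

### 1.2 New results

For $j=1,2$, let $\Sigma_j$ be a compact connected smooth $n$-manifold with nonempty boundary, $n\ge2$. Let $I\ni0$ be an open interval, with coordinate $s$, and let $\bar g_j$ be **any** smooth metric on $M_j=\Sigma_j\times I$.

Assume that $\Sigma_j=\Sigma_j\times\{0\}$ is minimal and *nondegenerate*, meaning that its Jacobi operator has no Dirichlet kernel. By the implicit function theorem, each small boundary value $f$ has a unique small extension $u^j_f$ with minimal graph. Let $A_j(f)$ be the area of that graph.

Let $\Gamma\neq\emptyset$ be an open subset of $\partial\Sigma_1$, smoothly identified with an open subset of $\partial\Sigma_2$. For a small $\delta>0$, put
$$\mathcal U=\{f\in C_c^\infty(\Gamma):\ \|f\|_{C^{2,\alpha}(\partial\Sigma_j)}<\delta,\ j=1,2\}.$$

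A *detector* at $P_j\in\Sigma_j\setminus\Gamma$ reads $m_j(f)=u^j_f(P_j)$ if $P_j$ is interior. If $P_j\in\partial\Sigma_j$, it reads $m_j(f)=V_ju^j_f(P_j)$, where $V_j$ is a fixed vector transverse to the boundary. We consider two hypotheses.

**(A)** $A_1-A_2$ is constant on $\mathcal U$.

**(D)** There are detectors with $m_1=m_2$ on $\mathcal U$, and $|\partial_s|_{\bar g_1}=|\partial_s|_{\bar g_2}$ on $\Gamma\times I$.

The last condition fixes the unit of length. It is automatic for products and in Fermi coordinates.

**Theorem 1.** *Let $n=2$ and let the $\Sigma_j$ be orientable. Assume (A) or (D). Then there is an isometry $F:\Sigma_1\to\Sigma_2$ with $F|_\Gamma=\mathrm{id}$. Its restriction to the interior $\Sigma_1^\circ$ extends to an isometry from a neighbourhood of $\Sigma_1^\circ$ in $(M_1,\bar g_1)$ onto a neighbourhood of $\Sigma_2^\circ$ in $(M_2,\bar g_2)$. Under (D), $F(P_1)=P_2$.*

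Compared with [CLT, CLLT2], the set $\Gamma$ is arbitrary and one detector suffices. The ambient metric is recovered without stability, a foliation or a known exterior.

**Theorem 2.** *In every dimension $n\ge2$, (D) implies (A).*

**Theorem 3.** *Let $n\ge3$, let $\Sigma_1=\Sigma_2$ as smooth manifolds, and let $\Gamma$ be the whole boundary. Suppose both hypersurfaces are strictly stable. Then (A) or (D) implies the conclusions of Theorem 1.*

In the setting of [CLLO], where $\Lambda_gf=\partial_\nu u_f$, we obtain the following.

**Corollary 4.** *Let $\bar g_j=g_j+ds^2$ and let $\Gamma$ be arbitrary. Assume that the $\Sigma_j$ are orientable if $n=2$, and equal as smooth manifolds if $n\geq3$. Suppose that for some points $P_j\in\partial\Sigma_j$,*
$$\Lambda_{g_1}f(P_1)=\Lambda_{g_2}f(P_2)\qquad\text{for all }f\in\mathcal U.$$
*Then there is an isometry $F:(\Sigma_1,g_1)\to(\Sigma_2,g_2)$ with $F|_\Gamma=\mathrm{id}$ and $F(P_1)=P_2$.*

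The linear analogue is false. For $n=2$ it fails by conformal invariance. For $n\ge3$, take a nonconstant harmonic $\phi\ge1$ whose boundary value is $1$ on $\Gamma$ and near $P$. Then $g$ and $\phi^{4/(n-2)}g$ have the same linearized readings but different volumes; compare [DKN].

**Corollary 5.** *In the setting of Theorem 1 or 3, suppose that every slice $\Sigma_j\times\{s\}$ is minimal and that (A) holds about every slice. Then $(\Sigma_1^\circ\cup\Gamma)\times I$ and $(\Sigma_2^\circ\cup\Gamma)\times I$ are isometric by a map that preserves $s$ and fixes $\Gamma\times I$.*

**Scope.** Theorem 3 and the cases $n\ge3$ of the corollaries use the preprint [O]. Nothing else depends on it. Orientability for $n=2$ is also assumed in [CLLT2], and is used implicitly in [CLLO]. I do not prove partial-data uniqueness for non-product metrics when $n\ge3$.

### 1.3 Results and ideas used

**Theorem GT** [GT, Theorem 1.1]. *On a fixed compact connected oriented Riemannian surface with boundary, a smooth real potential $q$ is determined by the Cauchy data on any nonempty open boundary set of those solutions of $(-\Delta+q)v=0$ that vanish on the rest of the boundary.*

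**Theorem O** [O, main theorem and its full-boundary corollary]. *Let $G_1,G_2$ be smooth metrics on a compact connected manifold with boundary, of dimension at least three. Let $\Gamma$ be a nonempty open boundary set. If the harmonic extensions of each $h\in C_c^\infty(\Gamma)$ have equal Dirichlet energies, then $G_1=F^*G_2$ for a diffeomorphism $F$ fixing $\Gamma$ pointwise.*

We also use the symbol of the DN map [LU], basic Riemann surface theory [Fo], and unique continuation, including for systems satisfying $|\Delta w|\le C(|w|+|\nabla w|)$ [Ar].

Several ideas have precedents. Linearizing at all nearby solutions is used in [SU, ABN]. Identifying points by the values of solutions comes from [LLS]. Recovering holomorphic functions through Carleman estimates is the strategy of [CLT] for full data. The differential forms in §6 are classical; see [BGG].

The main new step is to assemble the solutions of the linearized inverse problems into one contact transformation of unit sphere bundles. We then prove that it is induced by an isometry.

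## 2. Preliminaries

We omit $j$ when discussing a single manifold. We take $\delta$ so small that all graphs are nondegenerate, and strictly stable if $\Sigma$ is. By elliptic regularity and the implicit function theorem, $u_f(x)$ is jointly smooth when $f$ ranges over a finite-dimensional family in $\mathcal U$.

### 2.1 Variation formulas

The area of a graph is
$$\mathcal A(u)=\int\mathcal F(x,u,du)\,dx,\qquad \mathcal F(x,s,p)=W\sqrt{\det\bar g},\qquad W=|ds-p\cdot dx|_{\bar g}.$$
The upward unit normal $\mathbf n$ satisfies $ds-du=W\mathbf n^\flat$. Let $g_f$ be the induced metric of the graph of $u_f$, viewed on $\Sigma$. Differentiating twice gives
$$a:=\mathcal F_{pp}=W^{-2}\sqrt{\det g_f}\;g_f^{-1}.\tag{1}$$
Integrating the first-order terms by parts, we find smooth functions $q_f,q_f^\partial$ such that
$$d^2\mathcal A(u_f)(Wv,Wv)=\int_\Sigma(|dv|_{g_f}^2+q_fv^2)\,dV+\int_{\partial\Sigma}q^\partial_fv^2\,dS.\tag{2}$$

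The Jacobi operator is $L_f=-\Delta_{g_f}+q_f$. Put
$$\dot u_h=\partial_\epsilon u_{f+\epsilon h}|_{\epsilon=0},\qquad v_{f,h}=\dot u_h/W=\langle\dot u_h\partial_s,\mathbf n\rangle .$$
Then $L_fv_{f,h}=0$, and $d^2A(f)(h,h)$ equals (2) with $v=v_{f,h}$.

Call $\Gamma\times I$ the *wall*. Let $\gamma$ be its induced metric and $\mathbf e$ its outward unit normal. Use boundary coordinates $(x',y)$ with $y\le0$ in $\Sigma$. For a covector $\xi=\xi\cdot dx'\neq0$, set
$$\rho=\sqrt{\det\gamma},\qquad \zeta=ds-df,\qquad N=-\langle\mathbf n,\mathbf e\rangle,\qquad b=\frac{|\xi\wedge\zeta|_\gamma}{|\zeta|^2_\gamma}.$$
Note that $\rho$ and $b$ do not depend on the normal derivative $p_y$. The form $W\mathbf n^\flat$ restricts to $\zeta$ on the wall, and $\rho=|dy|_{\bar g}\sqrt{\det\bar g}$. Hence
$$|\zeta|_\gamma=W\sqrt{1-N^2},\qquad \mathcal F_{p_y}=\rho N,\qquad dA(f)h=\int_\Gamma h\,\rho N\,dx'.\tag{3}$$

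Write $a_{yy}=a(dy,dy)$, and define $a_{y\xi}$ and $a_{\xi\xi}$ similarly. The boundary of the graph has volume density $\rho|\zeta|$, and $\xi$ has length $|\xi\wedge\zeta|/|\zeta|$ on it. So (1) and (3) give
$$\sigma:=\sqrt{a_{yy}a_{\xi\xi}-a_{y\xi}^2}=\rho\,(1-N^2)\,b.\tag{4}$$

The derivative of $f\mapsto\rho N$ is $h\mapsto a(dy,d\dot u_h)$ plus a multiplication operator. It is therefore a first-order pseudodifferential operator with principal symbol $\sigma$.

### 2.2 Approximation

Let $L=-\Delta_g+q$ have no Dirichlet kernel. Let $v_h$ be the solution of $Lv=0$ with boundary value $h$. Put $\ell_P(v)=v(P)$ for interior $P$, and $\ell_P(v)=\partial_\nu v(P)$ for boundary $P$.

**Lemma 6.** *Let $\Gamma_0\subset\partial\Sigma$ be open and nonempty, and let $h$ range over $C_c^\infty(\Gamma_0)$.*

1. *The functionals $h\mapsto\ell_P(v_h)$, for $P\notin\overline{\Gamma_0}$, are linearly independent.*
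2. *At an interior point, the $v_h$ realize every 2-jet allowed by the equation.*
3. *At a point of $\Gamma_0$, they realize every 1-jet. They separate each point of $\Sigma^\circ\cup\Gamma_0$ from every other point of $\Sigma$.*

*Proof.* Apply $\ell_P$ to one variable of the Dirichlet Green function, and call the result $w_P$. It is integrable, and unbounded near $P$. Away from $P$ it is smooth, solves $Lw_P=0$, and vanishes on the boundary. Green's formula gives
$$\ell_P(z)=\int w_P\,Lz\,dV\quad\text{if }z|_{\partial\Sigma}=0,\qquad\quad \ell_P(v_h)=-\int h\,\partial_\nu w_P\,dS.\tag{5}$$
A linear relation yields a combination of the $w_P$ with zero Cauchy data on $\Gamma_0$. By unique continuation it vanishes off the poles, so all its coefficients vanish. This proves part 1.

Suppose a distribution $T$ of order at most two, supported at an interior point $P$, annihilates all $v_h$. The same argument shows that $w=L^{-1}T$ is supported at $P$. Since $L$ raises the order of such a distribution by exactly two, $w$ is a multiple of $\delta_P$. Thus $T$ is a multiple of $v\mapsto Lv(P)$. This proves part 2.

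For part 3, prescribe $h$ near the boundary points in question, and apply part 1 to a smaller boundary set away from them. ∎

## 3. Boundary determination and the detector

**Lemma 7.** *Let $m$ be a detector reading and $f\in\mathcal U$. Then $dm(f)h=\int_\Gamma hk\,dx'$, where $k$ is smooth and nonzero on a dense subset of $\Gamma$. Let $\chi\in C_c^\infty(\Gamma)$ be real and supported in a chart, and put $h_\lambda=\chi e^{i\lambda x'\cdot\xi}$. Then*
$$\lim_{\lambda\to\infty}\lambda^{-1}d^2m(f)(h_\lambda,\bar h_\lambda)=-2\int_\Gamma\chi^2\,N\,b\,k\,dx'.\tag{6}$$
*Here derivatives are extended complex multilinearly.*

*Proof.* Write $m(f)=\ell(u_f)$. Let $\mathcal Lz=W^{-1}L_f(z/W)\,dV$ be the linearized Euler–Lagrange operator. By (5), a nonzero multiple $w$ of $Ww_P$ satisfies $\ell(z)=\int w\,\mathcal Lz$ whenever $z|_{\partial\Sigma}=0$. Also by (5),
$$k=-a_{yy}\,\partial_yw.$$
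By Lemma 6(1), $k$ vanishes on no nonempty open subset of $\Gamma$.

At $y=0$, define
$$\mu(x')=\frac{\sigma-ia_{y\xi}}{a_{yy}},\qquad\vartheta=i\xi+\mu\,dy,$$
so that $a(\vartheta,\vartheta)=0$. Let $U=h_\lambda(x')\chi_0(y)e^{\lambda\mu y}$, where $\chi_0$ is a cutoff equal to $1$ near $0$. Then
$$|\mathcal LU|\le C(\lambda+\lambda^2|y|)e^{-c\lambda|y|}.$$
Hardy's inequality gives $\|\mathcal LU\|_{H^{-1}}\le C\|y\mathcal LU\|_{L^2}=O(\lambda^{-1/2})$. Hence $\dot u=\dot u_{h_\lambda}$ satisfies $\|\dot u-U\|_{H^1}=O(\lambda^{-1/2})$, and
$$\|\dot u\|_{L^2}+\|d\dot u-\lambda U\vartheta\|_{L^2}=O(\lambda^{-1/2}).$$
By elliptic regularity, $\dot u$ is bounded in $C^2$ outside any neighbourhood of $\operatorname{supp}\chi$.

Let $z$ be the second derivative of $u_f$ in the directions $h_\lambda,\bar h_\lambda$. It vanishes on the boundary. For smooth $\varphi$ vanishing on the boundary,
$$\int\varphi\,\mathcal Lz=-d^3\mathcal A(u_f)(\dot u,\bar{\dot u},\varphi).$$
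Choose a cutoff $\chi_1$ equal to $1$ near $\operatorname{supp}\chi$ and to $0$ near $P$. Since $w\in L^1$ and $\mathcal Lz$ is bounded on the support of $1-\chi_1$,
$$d^2m(f)(h_\lambda,\bar h_\lambda)=\ell(z)=-d^3\mathcal A(u_f)(\dot u,\bar{\dot u},\chi_1w)+O(1).$$

Only the terms containing both $d\dot u$ and $d\bar{\dot u}$ contribute at order $\lambda$. They concentrate at $y=0$, where $w=0$ and $dw=\partial_yw\,dy$. Writing a prime for $\partial/\partial p_y$, the limit in (6) is therefore
$$-\int_\Gamma\chi^2\,\partial_yw\,\frac{a'(\vartheta,\bar\vartheta)}{2\operatorname{Re}\mu}\,dx'.$$
Since $|\mu|^2=a_{\xi\xi}/a_{yy}$,
$$a'(\vartheta,\bar\vartheta)=\frac{a'_{\xi\xi}a_{yy}-2a_{y\xi}a'_{y\xi}+a_{\xi\xi}a'_{yy}}{a_{yy}}=2\sigma'\operatorname{Re}\mu .$$
Finally, (3) gives $\rho N'=a_{yy}$, so (4) gives $\sigma'=-2Nb\,a_{yy}$. Substituting proves (6). ∎

The next proposition contains Theorem 2.

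**Proposition 8.** *Assume (A) or (D). For $f\in\mathcal U$ and $x\in\Gamma$, we have $\gamma_1=\gamma_2$ at $(x,f(x))$, and $N_1=N_2$ and $W_1=W_2$ at $x$. Moreover, (A) holds.*

*Proof.* We first show that $b_1=b_2$ and $N_1=N_2$.

Assume (A). By (3), $\rho_1N_1=\rho_2N_2=:J$. Differentiating in $f$ and taking principal symbols gives
$$\rho_1b_1-J^2b_1/\rho_1=\rho_2b_2-J^2b_2/\rho_2 .$$
Perturb $f$ away from $x$. This leaves $\rho_j$ and $b_j$ at $x$ unchanged, while $J(x)$ fills an interval by Lemma 6(1). Comparing coefficients gives $\rho_1=\rho_2$ and $b_1=b_2$. Hence $N_1=N_2$.

Assume (D). Then $k_1=k_2$, so Lemma 7 gives $N_1b_1=N_2b_2$ for all $f$ and $\xi$. Fix $\xi$ and differentiate this identity in $f$. The derivative of $b_j$ is a real first-order differential operator, so its principal symbol is imaginary. Taking real parts of the principal symbols at $\xi$ gives
$$(1-N_1^2)b_1^2=(1-N_2^2)b_2^2 .$$
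Thus again $b_1=b_2$ and $N_1=N_2$.

Now fix $(x,f(x))$ and let $df(x)$ vary in an open set. Then
$$|\xi\wedge\zeta|_1^2\,|\zeta|_2^4=|\xi\wedge\zeta|_2^2\,|\zeta|_1^4$$
is an identity of polynomials in $df(x)$. The quadratic $|\zeta|_1^2$ has no real zero, so it is irreducible over $\mathbb R$. Its square cannot divide $|\xi\wedge\zeta|_1^2$, which has degree at most two. It therefore divides $|\zeta|_2^2$.

So $\gamma_1$ and $\gamma_2$ are proportional. The factor is $1$, by $\rho_1=\rho_2$ in case (A) and by the normalization of $\partial_s$ in case (D). Now (3) gives $W_1=W_2$, and $dA_1=dA_2$ on the convex set $\mathcal U$. ∎

## 4. The partial-data Calderón problem on an unknown surface

**Theorem 9.** *Let $(S_j,g_j)$ be compact connected orientable surfaces with a common nonempty open boundary set $\Gamma$, on which the induced metrics agree. Let $L_j=-\Delta_{g_j}+q_j$ have smooth real potentials and no Dirichlet kernel. Suppose there is a smooth function $c$ such that*
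$$\partial_\nu v^1_h-\partial_\nu v^2_h=ch\quad\text{on }\Gamma,\qquad h\in C_c^\infty(\Gamma).$$
*Then there is a conformal diffeomorphism $F:S_1\to S_2$ with $F|_\Gamma=\mathrm{id}$ and $v_h^1=v_h^2\circ F$ for all such $h$.*

*Proof.* In the arclength parameter, each DN map has symbol $|\xi|$ modulo order $-1$. Indeed, the order-zero term in the expansion of [LU] vanishes for surfaces, and the potential first enters at order $-1$. Hence $c=0$.

**Step 1: attach a cap and double.** Let $x$ be arclength on a small arc of $\Gamma$. By Borel's lemma, extend $x$ to a complex function $x+iy$ on $S_j$ that satisfies the Cauchy–Riemann equations to infinite order on the arc. Choose the orientations so that $y\geq0$ in $S_j$. In these coordinates the conformal structure continues smoothly as the Euclidean structure on $y<0$.

Attach to both surfaces the cap
$$\mathcal C=\{-\kappa(x)\le y<0\},$$
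where $\kappa\ge0$ is a smooth bump and $\Gamma'=\{\kappa>0\}$ is a relatively compact subarc. Put $\hat S_j=S_j\cup\mathcal C$.

Let $X_j$ be the Schottky double of $\hat S_j$. It is a closed Riemann surface with an antiholomorphic involution $\tau$ whose fixed set is $\partial\hat S_j$. The double $\mathcal D$ of $\mathcal C$ is a connected open set common to $X_1$ and $X_2$.

The equation $L_jv=0$ depends only on the conformal structure and the density $q_j\,dV_j$. Extend this density by zero to $\mathcal C$, and then evenly to $X_j$. The resulting potential is bounded.

Choose a fixed point $o\in\mathcal D$ of $\tau$. Choose a coordinate disc $\{|z|<2\}\subset\mathcal D$ centred at $o$, with $z\circ\tau=\bar z$. Put $Y_j=X_j\setminus\{|z|\le1\}$.

*Every $\tau$-odd solution $v$ on $Y_1$ agrees on $\mathcal D\cap Y_1$ with a solution $\tilde v$ on $Y_2$.* To see this, note that $v$ is locally in $H^2\cap C^1$ and vanishes on the fixed set of $\tau$. So its trace on $\partial S_1$ is supported in $\overline{\Gamma'}$. Keep $v$ on the cap, and use on $S_2$ the solution with this trace. Equality of the DN maps extends to this trace by density, so the Cauchy data match across $\Gamma'$. We obtain a weak solution on $\hat S_2\cap Y_2$ with zero trace on $\partial\hat S_2$. Odd reflection gives $\tilde v$.

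**Step 2: a uniform Carleman estimate.** The open Riemann surface $X_j\setminus\{o\}$ carries a nowhere vanishing holomorphic one-form, and the $\bar\partial$ equation is solvable on it [Fo]. Use the flat metric defined by this form. Then $\partial$ and $\bar\partial$ are global scalar operators, and the equation becomes
$$Lv:=(-4\partial\bar\partial+q)v=0,$$
with $q$ bounded on $Y_j$.

We claim that
$$\|e^{-\varphi}w\|_{L^2}\le C\|e^{-\varphi}Lw\|_{L^2},\qquad w\in H^2_{\rm comp}(Y_j),\tag{7}$$
for every real harmonic $\varphi$ on $Y_j$, with $C$ independent of $\varphi$.

Choose a real $\psi_0$ on $X_j\setminus\{o\}$ with $\partial\bar\partial\psi_0=1$. Put $\phi=K\psi_0-\varphi$ and $D=e^{\phi}\bar\partial e^{-\phi}$. Then $[D^*,D]=2K$, so
$$\|e^\phi\bar\partial w\|^2\ge2K\|e^\phi w\|^2.$$
By conjugation the same holds for $\partial$. Thus $\|e^\phi\partial\bar\partial w\|\ge2K\|e^\phi w\|$. Fix $K$ large enough to absorb $q$. Since $\psi_0$ is bounded on $Y_j$, (7) follows.

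By duality, using (7) for $-\varphi$, the equation $Lr=G$ has a solution on $Y_j$ with $\|e^{-\varphi}r\|\le C\|e^{-\varphi}G\|$.

**Step 3: growing solutions.** Let $\Phi$ be a nonconstant meromorphic function on $X_1$ whose only pole is $o$, with $\Phi\circ\tau=\bar\Phi$. Put $\varphi=\operatorname{Re}\Phi$.

Approximate $q$ in $L^2(Y_1)$ by functions $q_\epsilon\in C_c^\infty(Y_1\setminus\{\partial\Phi=0\})$. Solve $4\bar\partial r_\epsilon=q_\epsilon/\partial\Phi$ on $X_1\setminus\{o\}$. Then
$$L\big(e^{\lambda\Phi}(1+r_\epsilon/\lambda)\big)=e^{\lambda\Phi}\big(q-q_\epsilon+\lambda^{-1}Lr_\epsilon\big).$$
Correct the error using Step 2, and let $\epsilon\to0$ slowly as $\lambda\to\infty$. This gives solutions $V_\lambda=e^{\lambda\Phi}(1+o_{L^2}(1))$ on $Y_1$. The odd solutions $v_\lambda=V_\lambda-V_\lambda\circ\tau$ satisfy
$$e^{-\lambda\varphi}v_\lambda=2i\sin(\lambda\operatorname{Im}\Phi)+o_{L^2}(1).\tag{8}$$
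By the Riemann–Lebesgue lemma, the $L^2$ norm of (8) on any fixed disc is bounded away from zero for large $\lambda$.

**Step 4: transfer of $\varphi$.** Let $\tilde\varphi$ be harmonic on $Y_2$ with $\tilde\varphi=\varphi$ on $|z|=1$. We claim that $\tilde\varphi=\varphi$ on the annulus $1<|z|<2$.

Suppose that $\varphi-\tilde\varphi>2\epsilon>0$ on a disc $O$ compactly contained in the annulus. Choose a thin collar of $|z|=1$, disjoint from $O$, on which $|\varphi-\tilde\varphi|<\epsilon$. Let $\chi\in C_c^\infty(Y_2)$ equal $1$ outside this collar.

The function $v_\lambda$ is harmonic in the annulus. By (8) and interior estimates on discs of radius $1/\lambda$,
$$|v_\lambda|+|dv_\lambda|\le C\lambda^2e^{\lambda\varphi}\quad\text{on }\operatorname{supp}d\chi.$$
Apply (7) to $\chi\tilde v_\lambda$ with the weight $\lambda\tilde\varphi$. Since $\tilde v_\lambda=v_\lambda$ in the annulus,
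$$C^{-1}e^{2\epsilon\lambda}\le\|e^{-\lambda\tilde\varphi}\chi\tilde v_\lambda\|\le C\lambda^2e^{\epsilon\lambda}.$$
This is impossible for large $\lambda$. So $\varphi\le\tilde\varphi$, and replacing $\Phi$ by $-\Phi$ gives equality.

**Step 5: the conformal map.** By Step 4, the germ of $d\Phi$ at $o$ extends to a meromorphic differential on $X_2$. On $Y_2$ it is twice the $(1,0)$-part of $d\tilde\varphi$. The same applies to $\Phi^2$. Hence the germ of $\Phi=d(\Phi^2)/(2\,d\Phi)$ extends meromorphically to $X_2$.

Every meromorphic function on $X_1$ with no pole outside $o$ has the form $\Phi_1+i\Phi_2$ with $\Phi_k\circ\tau=\bar\Phi_k$. By Riemann–Roch, every meromorphic function is a quotient of two functions with no pole outside $o$. Exchanging the roles of the surfaces, we see that their function fields coincide as fields of germs at $o$.

This isomorphism of fields is induced by a biholomorphism $F:X_1\to X_2$. Meromorphic functions separate points, so $F$ is the identity on the connected set $\mathcal D$. It follows that $F$ commutes with $\tau$. Thus it maps $\hat S_1$ onto $\hat S_2$ and $S_1$ onto $S_2$, and it fixes $\overline{\Gamma'}$.

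**Step 6: the potential.** Pull the second equation back by $F$. Theorem GT, applied on $\Gamma'$, gives $F^*(q_2\,dV_2)=q_1\,dV_1$. Hence $v_h^1=v_h^2\circ F$ for $h\in C_c^\infty(\Gamma')$.

Let $x\in\Gamma\setminus\overline{\Gamma'}$. For these $h$, the number $\partial_\nu v_h^2(x)=\partial_\nu v_h^1(x)$ is a fixed multiple of $\partial_\nu v_h^2(F(x))$. Lemma 6(1) forces $F(x)=x$. Thus $F$ fixes $\Gamma$, and $v_h^1=v_h^2\circ F$ for all $h\in C_c^\infty(\Gamma)$. ∎

## 5. The contact transformation

From now on, assume the hypotheses of Theorem 1 or Theorem 3.

**Lemma 10.** *For each $f\in\mathcal U$ there are a diffeomorphism $F_f:\Sigma_1\to\Sigma_2$ fixing $\Gamma$ and a function $c_f>0$ such that*
$$v^2_{f,h}\circ F_f=c_f\,v^1_{f,h},\qquad h\in C_c^\infty(\Gamma).\tag{9}$$
*If $n=2$, then $c_f=1$. If $n\ge3$, then*
$$F_f^*g_f^2=c_f^{-4/(n-2)}g^1_f.\tag{10}$$
*On finite-dimensional families of $f$, both $F_f(x)$ and $c_f(x)$ are jointly smooth for $x\in\Sigma_1^\circ\cup\Gamma$.*

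*Proof.* By Proposition 8, $d^2A_1(f)=d^2A_2(f)$, and both $W$ and the boundary metrics agree on $\Gamma$. If $n=2$, formula (2) shows that Theorem 9 applies to the Jacobi operators. In this case put $w^j_{f,h}=v^j_{f,h}$.

If $n\ge3$, strict stability gives $\phi_j:=v^j_{f,1}>0$. The function $w^j_{f,h}=v^j_{f,h}/\phi_j$ has boundary value $h$ and is harmonic for $G_j=\phi_j^{4/(n-2)}g^j_f$. Use (2) and the identity
$$|d(\phi w)|^2=\phi^2|dw|^2+\langle d\phi,d(\phi w^2)\rangle .$$
They show that the $G_j$-energy of $w^j_{f,h}$ is
$$d^2A_j(f)(h,h)-d^2A_j(f)(1,h^2).$$
So Theorem O gives $F_f$ with $F_f^*G_2=G_1$. Then (9) and (10) hold with $c_f=(\phi_2\circ F_f)/\phi_1$.

In both cases $w^1_{f,h}=w^2_{f,h}\circ F_f$. Suppose $(f_k,x_k)\to(f,x)$ with $x\in\Sigma_1^\circ\cup\Gamma$. Any limit point $x_*$ of $F_{f_k}(x_k)$ satisfies $w^2_{f,h}(x_*)=w^2_{f,h}(F_f(x))$ for all $h$. Lemma 6(3) gives $x_*=F_f(x)$, which proves continuity.

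By Lemma 6, some $n$ of the functions $w^2_{f,h}$ have independent differentials at $F_f(x)$. Smoothness follows from the inverse function theorem with parameters. ∎

Let $\pi:SM\to M$ be the unit sphere bundle. At $\mathbf n\in SM$, choose an orthonormal basis $e_i$ of $\mathbf n^\perp$, and define the coframe
$$\theta=\langle d\pi,\mathbf n\rangle,\qquad\omega_i=\langle d\pi,e_i\rangle,\qquad\eta_i=\langle\nabla\mathbf n,e_i\rangle.$$
Then $d\theta=\sum\eta_i\wedge\omega_i$, so $\theta$ is a contact form. Its Reeb field $R$ generates the geodesic flow.

The lift of a hypersurface by its unit normal has tangent plane
$$\Pi_S=\{\theta=0,\ \eta=S\omega\},$$
where $S$ is the shape operator. The hypersurface is minimal exactly when $\operatorname{tr}S=0$.

A *family* is a map $f_t=\sum_{i=1}^kt_ih_i$ with $h_i\in C_c^\infty(\Gamma)$, restricted to those $t$ for which $f_t\in\mathcal U$. Let $\mathbf n^j_f(x)\in SM_j$ be the upward normal of the graph of $u_f^j$ over $x$. Define
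$$E_1(t,x)=\mathbf n^1_{f_t}(x),\qquad E_2(t,x)=\mathbf n^2_{f_t}(F_{f_t}(x)).$$
Since $\theta$ annihilates directions tangent to a graph,
$$E_1^*\theta=\sum_i v^1_{f_t,h_i}\,dt_i,\qquad E_2^*\theta=\sum_i (v^2_{f_t,h_i}\circ F_{f_t})\,dt_i.$$
Thus (9) says that
$$E_2^*\theta=c\,E_1^*\theta.\tag{11}$$
Upward unit vectors correspond to 1-jets of graphs. So $E_1$ is a submersion wherever the 1-jets of the $v^1_{f_t,h_i}$ span all 1-jets.

**Lemma 11.** *Near an interior point where $E_1$ is a submersion, $E_2=\Psi\circ E_1$ for a local diffeomorphism $\Psi$ from $SM_1$ to $SM_2$. The function $c$ descends to $SM_1$, and $\Psi^*\theta=c\,\theta$.*

*At each point of the domain of $\Psi$, there is a nonempty open set of trace-free symmetric $S$ with the following property. The plane $\Pi_S$ is tangent to the lift of a graph $u^1_f$, and $d\Psi|_{\Pi_S}$ is the lift of $dF_f$.*

*Proof.* By (11),
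$$E_2^*(\theta\wedge(d\theta)^n)=c^{n+1}E_1^*(\theta\wedge (d\theta)^n)\ne0.$$
So $E_2$ is also a submersion. Let $H$ be the common kernel of the forms $E_j^*\theta$. Then $\ker dE_j$ is the null space of $d(E_j^*\theta)|_H$, which by (11) does not depend on $j$. The two submersions therefore have the same local fibres. This gives $\Psi$, and (11) then gives $\Psi^*\theta=c\,\theta$.

Fix a point $E_1(t,x)$. Adding functions $h_i$ to the family does not change the germs of $\Psi$ and $c$ there, because the original $E_1$ is an open map. By Lemma 6(2), we may add finitely many so that $t\mapsto j^2u^1_{f_t}(x)$ is a submersion into the manifold of 2-jets satisfying the minimal surface equation. Varying the 2-jet while keeping the 1-jet fixed gives the open set of $S$. ∎

## 6. Rigidity

Let $\Omega$ be a connected relatively open set that meets $\Gamma$ and has compact closure in $\Sigma_1^\circ\cup\Gamma$. By Lemma 6 and compactness, any family can be enlarged so that $E_1$ is a submersion on $B\times\Omega$, where $B$ is a small ball about $t=0$.

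**Proposition 12.** *Near every interior point of $B\times\Omega$, the map $\Psi$ is the differential of a local isometry $\psi$ from $M_1$ to $M_2$. Consequently $(\pi E_1)^*\bar g_1=(\pi E_2)^*\bar g_2$ on $B\times\Omega$.*

In the proof, a tilde denotes the pullback by $\Psi$ of a form on $SM_2$.

Suppose that $d\Psi$ preserves the vertical distribution $\{\theta=\omega_i=0\}$. Then $\Psi$ locally covers a diffeomorphism $\psi$, and the identity $\Psi^*\theta=c\,\theta$ reads
$$\psi^*\big(\Psi(\mathbf n)^\flat\big)=c(\mathbf n)\,\mathbf n^\flat.\tag{12}$$

### 6.1 Proof for $n\ge3$

By (10) and Lemma 11,
$$\sum\tilde\omega_i^2=c^{-4/(n-2)}\sum\omega_i^2$$
on $\Pi_S$, for an open set of trace-free symmetric $S$. For $\omega\ne0$, the map $S\mapsto S\omega$ is onto. So these planes fill an open subset of $\ker\theta$, and the identity holds on all of $\ker\theta$. The null spaces of the two sides are the vertical spaces. Thus $\psi$ exists.

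Over a fixed base point, $\psi^*\bar g_2=c(\mathbf n)^{-4/(n-2)}\bar g_1$ on $\mathbf n^\perp$, for an open set of $\mathbf n$. Any two of these hyperplanes intersect nontrivially, and their union has interior. Hence $c$ is independent of $\mathbf n$, and $\psi^*\bar g_2=c^{-4/(n-2)}\bar g_1$.

Taking norms in (12) gives $c^{-2/(n-2)}=c$. So $c=1$, the map $\psi$ is an isometry, and $\Psi=d\psi$. ∎

### 6.2 Proof for $n=2$

Here $c=1$, so $\Psi$ preserves $\theta$ and $R$. Orient the surfaces so that $F_0$ preserves orientation. Then every $F_f$ does, since it fixes $\Gamma$. Give $M_j$ the product orientation, and take $(e_1,e_2,\mathbf n)$ positively oriented.

The forms
$$\alpha_0=\omega_1\wedge\omega_2,\qquad\alpha_1=\eta_1\wedge\omega_2+\omega_1\wedge\eta_2,\qquad\alpha_2=\eta_1\wedge\eta_2$$
are globally defined on $SM$ and are annihilated by $\iota_R$. With $r=\operatorname{Ric}(\mathbf n,\mathbf n)$, they satisfy
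$$d\alpha_0=\theta\wedge\alpha_1,\qquad \operatorname{Lie}_R\alpha_1=2\alpha_2-r\alpha_0.\tag{13}$$

The first identity follows from the structure equations
$$d\omega_1=-\omega_2\wedge\varpi+\theta\wedge\eta_1,\qquad d\omega_2=\omega_1\wedge\varpi+\theta\wedge\eta_2,\qquad\varpi=\langle\nabla e_1,e_2\rangle.$$
For the second, use a frame parallel along geodesics. The Jacobi equation gives $\operatorname{Lie}_R\omega_i=\eta_i$ and $\operatorname{Lie}_R\eta_i=-\sum_k K_{ik}\omega_k$, where the curvature matrix $K$ has trace $r$.

Put $\omega=\omega_1+i\omega_2$ and $\eta=\eta_1+i\eta_2$. Direct multiplication gives
$$\bar\eta\wedge\omega=d\theta+i\alpha_1,\qquad\alpha_1^2=(d\theta)^2,\qquad\alpha_1\wedge d\theta=\alpha_0\wedge d\theta=\alpha_0\wedge\alpha_1=\alpha_0^2=0.\tag{14}$$

**Step 1: $\tilde\alpha_1=\alpha_1$.** The two-forms annihilated by $\iota_R$ have the basis
$$d\theta,\quad\alpha_1,\quad\alpha_0,\quad\alpha_2,\quad\operatorname{Re}(\eta\wedge\omega),\quad\operatorname{Im}(\eta\wedge\omega).$$
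For trace-free symmetric $S$, the plane $\Pi_S$ is given by $\eta=z\bar\omega$ for some $z\in\mathbb C$. On it,
$$d\theta=\alpha_1=0,\qquad\alpha_2=-|z|^2\alpha_0,\qquad\eta\wedge\omega=2iz\,\alpha_0.$$

By Lemma 11 and the minimality of the second graphs, $\tilde\alpha_1$ vanishes on these planes for an open set of $z$. The functions $1,|z|^2,\operatorname{Re}z,\operatorname{Im}z$ are linearly independent on any open set. So $\tilde\alpha_1$ is a combination of $d\theta$ and $\alpha_1$. Applying (14) to both structures gives $\tilde\alpha_1=\pm\alpha_1$.

With the minus sign we would have $\bar{\tilde\eta}\wedge\tilde\omega=\eta\wedge\bar\omega$. Then $\tilde\omega$ would lie in the span of $\eta$ and $\bar\omega$, so it would be a multiple of $\bar\omega$ on $\Pi_S$. This contradicts the fact that $F_f$ preserves orientation.

**Step 2: unique continuation for $\beta=\tilde\alpha_0-\alpha_0$.** By Step 1 and (13), $d\beta=0$. Also $\iota_R\beta=0$, so $\operatorname{Lie}_R\beta=0$. From (14),
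$$\beta\wedge d\theta=0,\qquad\beta\wedge\alpha_1=0,\qquad\beta\wedge\alpha_0=-\tfrac12\beta\wedge\beta.\tag{15}$$
Apply $\operatorname{Lie}_R$ to the middle identity. By (13), $2\beta\wedge\alpha_2=r\,\beta\wedge\alpha_0$. Hence
$$\beta\wedge(\alpha_2-\alpha_0)=\frac{2-r}{4}\,\beta\wedge\beta.\tag{16}$$

Let $T$ be a small connected four-dimensional transversal to $R$. Give it the metric $\sum(\omega_i^2+\eta_i^2)$ and the orientation $(d\theta)^2$. Its self-dual two-forms are spanned by $d\theta$, $\alpha_1$ and $\alpha_2-\alpha_0$.

By (15) and (16), the self-dual part of $\beta|_T$ is $\beta^+=Q(\beta,\beta)$ for a smooth bilinear bundle map $Q$. Since $*\beta=2\beta^+-\beta$,
$$d\beta=0,\qquad d{*\beta}=2\,d\big(Q(\beta,\beta)\big).$$
Each term on the right contains an undifferentiated factor $\beta$. So $d^*\beta=\mathcal B\beta$ for a smooth bundle map $\mathcal B$, whose coefficients involve the fixed smooth tensors $\beta$ and $\nabla\beta$.

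The Hodge Laplacian of $\beta$ is therefore $d(\mathcal B\beta)$. Locally the components satisfy
$$|\Delta\beta_{ik}|\le C(|\beta|+|\nabla\beta|).$$
By [Ar] and invariance under $R$, if $\beta$ vanishes on a nonempty open subset of a flow box over $T$, then it vanishes on the whole box.

**Step 3: starting at the wall.** The form
$$\hat\beta=E_2^*\alpha_0-E_1^*\alpha_0$$
is smooth on all of $B\times\Omega$. In the interior it locally equals $E_1^*\beta$. So it is closed, up to the boundary.

On $B\times(\Omega\cap\Gamma)$, both maps $\pi E_j$ equal $(t,x)\mapsto(x,f_t(x))$. The form $\alpha_0$ is the pullback of $\iota_{\mathbf n}\mathrm{vol}$, which restricts on the wall to $-N$ times the wall's area form. By Proposition 8, the pullback of $\hat\beta$ to this boundary is zero.

Since $E_1$ is a submersion, there is a boundary point with $N\ne0$. Near it choose a smooth vector field $\hat R$ with $dE_1(\hat R)=R$. It is transverse to the boundary because $N\neq0$.

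We have $\iota_{\hat R}\hat\beta=0$ in the interior, and hence on the boundary. So all components of $\hat\beta$ vanish at nearby boundary points. Since $\operatorname{Lie}_{\hat R}\hat\beta=0$, the form $\hat\beta$ vanishes on a nonempty open set.

**Step 4: conclusion.** The interior of $B\times\Omega$ is connected. Steps 2 and 3 therefore give $\hat\beta=0$ throughout it, so $\tilde\alpha_0=\alpha_0$.

The null space of $\alpha_0$ in $\ker\theta$ is the vertical space. Hence $\Psi$ covers a map $\psi$. By (12) with $c=1$, $\psi^*$ preserves the lengths of an open cone of covectors at each point. So $\psi$ is an isometry and $\Psi=d\psi$. ∎

## 7. Proofs of the main results

**Proof of Theorems 1 and 3.** Put $F=F_0$. Every interior point lies in some admissible $\Omega$. Near that point, Proposition 12 at $t=0$ gives an ambient isometry $\psi$ that extends $F$ and preserves the upward normal. Thus $F$ is an isometry in the interior, and by continuity everywhere.

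Each such $\psi$ is given by
$$\exp\big(r\,\mathbf n^1_0(x)\big)\longmapsto\exp\big(r\,\mathbf n^2_0(F(x))\big).$$
This formula defines a single diffeomorphism between tubular neighbourhoods of the two interiors. It is an isometry after shrinking them.

Under (D), the identity $dm_1(0)=dm_2(0)$ and (9) show that $\ell_{F(P_1)}$ and $\ell_{P_2}$ are proportional on the functions $v^2_{0,h}$. Lemma 6(1) gives $F(P_1)=P_2$. ∎

**Proof of Corollary 4.** Delete $P_1$ and $P_2$ from $\Gamma$ if necessary. Then (D) holds. For $n=2$, apply Theorem 1.

For $n\ge3$, Theorem 2 gives $d^2A_1(0)=d^2A_2(0)$. For a product, this quadratic form is the Dirichlet energy of the harmonic extension. Theorem O gives $F$, and Lemma 6(1) gives $F(P_1)=P_2$.

In both cases, $F$ fixes the deleted points by continuity. ∎

**Proof of Corollary 5.** The positive Jacobi field $\langle\partial_s,\mathbf n\rangle$ makes every slice strictly stable. Let $F^s$ be the isometry obtained at level $s$, and put $\overline F(x,s)=(F^s(x),s)$. This map is bijective. It suffices to show that it is a local isometry near $\Omega\times\{0\}$, since the other levels are treated in the same way.

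Include in the family a function $h\ge0$ that is positive on $\overline\Omega\cap\Gamma$. By stability, $\dot u_h^1>0$ on $\overline\Omega$. So the graphs of $u^1_{th}$ foliate a neighbourhood of $\overline\Omega\times\{0\}$. Apply Proposition 12 on a slightly larger set than $\Omega$. It shows that
$$\psi\big(x,u^1_{th}(x)\big)=\big(F_{th}(x),\,u^2_{th}(F_{th}(x))\big)$$
defines a local isometry on that neighbourhood, equal to the identity on the wall.

For small $s$, the hypersurface $\psi(\Omega\times\{s\})$ is minimal and locally a graph. Along the wall it has the same boundary as $\Sigma_2\times\{s\}$. It also has the same contact angle, by Proposition 8 at level $s$.

The difference of two minimal graphs solves a linear elliptic equation. Unique continuation therefore gives $\psi(\Omega\times\{s\})\subset\Sigma_2\times\{s\}$. Now $\psi(\cdot,s)$ and $F^s$ are local isometries on the connected set $\Omega$ that fix an open piece of the boundary, so they coincide. Thus $\overline F=\psi$ near $\Omega\times\{0\}$. ∎
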